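\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\spert}{\sigma_z^{\mathrm{pert}}}
\newcommand{\ev}[1]{\left<#1\right>}
\newcommand{\Step}[2]{\medskip\noindent\underline{Step (#1):} \textit{#2}\smallskip}

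\begin{document}

\title[The $Z(N)$ Interface Tension in Hot Yang-Mills Theory]{The $Z(N)$ Interface Tension in Hot Yang-Mills Theory:\\ A Proof of the One-Loop Formula on the Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hot Yang-Mills theory has one phase for each element of the center of the gauge group. The tension of a wall between two phases, which is also the area law coefficient of the spatial 't~Hooft loop, was computed semiclassically by Bhattacharya, Gocksch, Korthals Altes and Pisarski in 1991. Their wall is not a critical point of the classical action, and the phases on its two sides are not accessible to perturbation theory at long distances. In this paper, we prove that their calculation nevertheless gives the true weak coupling asymptotics of Wilson's lattice theory. The result holds for every compact, simply connected, simple gauge group in two or more space dimensions. It is uniform in the volume, and uniform in the number of time slices up to a small power of the inverse coupling. For $SU(N)$ we obtain (i) the Casimir scaling law $k(N-k)$ for the tensions of $k$-walls; (ii) the continuum formula $4\pi^2k(N-k)T^2/(3g\sqrt{3N})$ as a limit of exact lattice expectations. We also prove the conjecture of the same authors that the wall of least action follows a straight line in the Cartan subalgebra.
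\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Yang-Mills theory at temperature $T$ describes gauge fields on a Euclidean space-time whose time direction is a circle of length $1/T$. In the lattice formulation, space-time is
$$\Lambda=\Z/N_t\times(\Z/L)^d,\qquad d\geq 2,$$
and $T=1/N_t$ in lattice units. We take the gauge group $G$ to be compact, simply connected and simple, and we realize it as a group of unitary matrices with the Hilbert-Schmidt norm $\|\cdot\|$. A configuration assigns an element $U_\mu(x)\in G$ to each link $(x,\mu)$, $0\leq\mu\leq d$. Its Wilson action is
\begin{equation}
S(U)=\sum_p s(U_p),\qquad s(h)=\tfrac12\|h-1\|^2,
\end{equation}
where $U_p=U_\mu(x)U_\nu(x+e_\mu)U_\mu(x+e_\nu)^{-1}U_\nu(x)^{-1}$ for the plaquette $p=(x;\mu,\nu)$, $\mu<\nu$. We write $\PP$ and $\ev{\cdot}$ for probability and expectation under $\cZ^{-1}e^{-\beta S}dU$, with $dU$ the product of normalized Haar measures. For $SU(N)$ in its defining representation, $\beta=2/g^2$, where $g$ is the bare coupling.

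The holonomy around the time circle over a point $y$ of space is the Polyakov loop
$$P(y)=U_0(0,y)U_0(1,y)\cdots U_0(N_t-1,y).$$
For $z$ in the center $Z(G)$, let $C_z$ be the operation of multiplying by $z$ all the $U_0(x)$ with $x_0=0$. It preserves $S$ and replaces $P$ by $zP$. At high temperature this symmetry is broken, and the resulting phases are separated by walls. Following 't~Hooft \cite{tH78,tH79}, one forces such a wall into the system by twisting a stack of plaquettes. For $R\leq L$, let $\mathcal P_R$ consist of the plaquettes $(x;0,1)$ with $x_0=x_1=0$ and $0\leq x_2,\dots,x_d<R$, and set
\begin{equation}
H_{z,R}=\exp\Big(-\beta\sum_{p\in\mathcal P_R}\big(s(z^{-1}U_p)-s(U_p)\big)\Big),\qquad
\sigma_z(R,L)=-\frac{\log\ev{H_{z,R}}}{R^{d-1}}.
\end{equation}
For $d=3$, the observable $H_{z,R}$ is the spatial 't~Hooft loop around an $R\times R$ square. For $R=L$, its expectation is the ratio of the twisted and untwisted partition functions. The value of $\sigma_z(R,L)$ for large $R$ is the exact \textit{interface tension}.

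There is also a perturbative prescription for this quantity, due to Bhattacharya, Gocksch, Korthals Altes and Pisarski \cite{BGKP91,BGKP92}. Fix a Cartan subalgebra $\ft$ of the Lie algebra $\g$, and normalize the roots so that $\Ad(e^\theta)$, $\theta\in\ft$, acts on the root spaces by $e^{i\alpha(\theta)}$. Gaussian fluctuations about a constant Polyakov loop $P$, conjugate to $e^\theta$, generate the Gross-Pisarski-Yaffe-Weiss potential \cite{GPY,Wei}
\begin{equation}\label{eq:V}
V(P)=\sum_{\alpha>0}v(\alpha(\theta)),\qquad
v(\phi)=(d-1)\int_{[-\pi,\pi]^d}\log\Big(1+\frac{\sin^2(\phi/2)}{\sinh^2(N_t\omega(\xi)/2)}\Big)\frac{d\xi}{(2\pi)^d}.
\end{equation}
Here $\omega(\xi)\geq0$ is defined by $\sinh^2(\omega/2)=\sum_j\sin^2(\xi_j/2)$. One then adds the classical gradient energy and minimizes
\begin{equation}\label{eq:I}
\mathcal I(P)=\int\Big(\frac{\beta}{2N_t}\|P'(t)\|^2+V(P(t))\Big)dt
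\end{equation}
over paths in $G$ from $1$ to $z$, defined on intervals of arbitrary length.

There is a unique $Y_z\in\ft$ with $e^{2\pi Y_z}=z$ and $\alpha(Y_z)\in\{0,1\}$ for all $\alpha>0$. Let $n(z)$ be the number of positive roots with $\alpha(Y_z)=1$, and define $\kappa>0$ by
\begin{equation}\label{eq:kappa}
\sum_{\alpha>0}\alpha(\theta)^2=\kappa\|\theta\|^2,\qquad\theta\in\ft .
\end{equation}
Minimizing \eqref{eq:I} among \textit{straight} paths $P(t)=e^{\phi(t)Y_z}$ gives the perturbative tension
\begin{equation}\label{eq:pert}
\spert=n(z)\sqrt{\frac{2\beta}{\kappa N_t}}\int_0^{2\pi}\sqrt{v(\phi)}\,d\phi .
\end{equation}

The passage from $\sigma_z(R,L)$ to \eqref{eq:pert} is not an ordinary saddle point expansion. It balances a classical term against a one-loop term, which is why the answer has order $\sqrt\beta$ and not $\beta$. Moreover, the tension is a surface term in the difference of two free energies of the order of the volume, and the perturbative expansion of these free energies breaks down in the infrared \cite{Lin}. We are thus led to the following

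\medskip
\noindent\textbf{Question:} \textit{Does the one-loop formula describe the interface tension of the full lattice measure, when the volume is allowed to be arbitrarily large before the coupling is sent to zero?}
\medskip

We show that it does. Put
$$b=\frac{1}{200(d+4)(d+7)};$$
we have made no attempt to optimize this exponent.

\begin{MainThm}\label{Thm1}
Let $d\geq2$, let $G$ be as above, and let $z\in Z(G)$, $z\neq1$.
\begin{enumerate}
\item The infimum of $\mathcal I$ over all Lipschitz paths from $1$ to $z$ is $\spert$.
\item There are constants $C$ and $\beta_0$, depending only on $d$ and the matrix group $G$, with the following property. If $\beta\geq\beta_0$, $1\leq N_t\leq\beta^b$, $L$ is a power of two and $\beta^2\leq R\leq L$, then
\begin{equation}\label{eq:main}
\big|\sigma_z(R,L)-\spert\big|\leq C\beta^{-b}\,\spert .
\end{equation}
\item In particular, \eqref{eq:main} holds for the twisted partition function ($R=L$), and for all 't~Hooft loops with $R\geq\beta^2$ in any infinite volume limit of the measures in (ii).
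\end{enumerate}
\end{MainThm}

For $SU(N)$ and $z=e^{2\pi i/N}$, the minimality of the straight path was proved in \cite{BGKP92} for $N=3$ and $N=\infty$, and conjectured there for $4\leq N<\infty$. Giovannangeli and Korthals Altes \cite{GK} assumed it for general $z$, showed local minimality, and checked the case $N=4$ numerically. Our proof of (i) is short and applies equally to the continuum potential used in those papers, see Proposition \ref{Prop:straight}.

Statement (ii) is the main result. The closest rigorous work that we know concerns the existence of the deconfined phase. Borgs and Seiler \cite{BS} established it for $d\geq3$ using infrared bounds. Tomboulis and Yaffe \cite{TY} established it for $SU(2)$ using chessboard estimates and a Peierls argument, and they related 't~Hooft's flux free energies to other order parameters. These arguments do not determine the size of the tension, and we know of no earlier proof of its leading asymptotics for any nonabelian group.

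Next, we specialize to the case of physical interest.

\begin{MainThm}\label{Thm2}
Let $d=3$ and $G=SU(N)$ in its defining representation. Write $\sigma_k$ for $\sigma_z(R,L)$ with $z=e^{2\pi ik/N}$, $0<k<N$, and assume the hypotheses of Theorem \ref{Thm1}(ii).
\begin{enumerate}
\item The tensions obey Casimir scaling:
$$\frac{\sigma_k}{\sigma_1}=\frac{k(N-k)}{N-1}+O(\beta^{-b}).$$
\item If $\beta\to\infty$ and $N_t\to\infty$, then, with $T=1/N_t$ and uniformly in $R$ and $L$,
\begin{equation}\label{eq:cont}
\sigma_k=(1+o(1))\,\frac{4\pi^2\,k(N-k)}{3\sqrt{3N}}\,\frac{T^2}{g}.
\end{equation}
\end{enumerate}
\end{MainThm}

Formula \eqref{eq:cont} is the prediction of \cite{BGKP91} for $k=1$ and of \cite{GK} for general $k$. Its interpretation in terms of 't~Hooft loops is developed in \cite{KKS}. For fixed $N_t$, formula \eqref{eq:pert} is the lattice-corrected prediction that de Forcrand and Noth \cite{dFN} compared with simulations; Casimir scaling was tested numerically by Bursa and Teper \cite{BT}. We stress that Theorem \ref{Thm2}(ii) is a limit in which the temperature tends to infinity in physical units. A continuum limit at fixed temperature would require $N_t$ to be exponentially large in $\beta$, and we do not treat it.

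The proof never attempts to control the pure phases at long distances. Its only computation is a Laplace approximation on a block whose side is a small power of $\beta$, and the important feature of this approximation is that it is uniform in the boundary condition. To bound the tension from below, we assign to each block the length by which the Polyakov loop advances across it, measured in the metric determined by \eqref{eq:I}. Chessboard estimates then let us pay the error of the Laplace approximation only on blocks that belong to the wall. To bound the tension from above, we use reflection positivity to make the gauge field nearly flat on two parallel planes. This costs $O(N_t\log\beta)$ per unit area, which is negligible, and we insert an abelian wall between the planes.

Several ingredients are taken from earlier work. The Gaussian approximation on small boxes in axial gauge follows Chatterjee's computation of the leading term of the free energy \cite{Cha}. Chessboard estimates are due to Fr\"ohlich, Israel, Lieb and Simon \cite{FILS}, and their combination with Gaussian free energies is familiar from the theory of order by disorder \cite{BCK}. Bounding an energy from below by a length is the device of Bogomolny and of Modica and Mortola, see \cite{Bog,Mod}.

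The paper is organized as follows. Section \ref{Sec:Measure} collects the properties of the lattice measure that we need. Section \ref{Sec:Pert} solves the variational problem \eqref{eq:I} and proves the Laplace approximation. Section \ref{Sec:Exact} compares the exact tension with the perturbative one and proves both theorems. We close with some open questions. A determinant calculation and a lemma about lattice clusters are given in the appendices.

\section{The Lattice Measure}\label{Sec:Measure}

\subsection{Scales and blocks}

From now on we assume the hypotheses of Theorem \ref{Thm1}(ii), with $\beta$ as large as needed. The letters $C,c$ and the constants in $O(\cdot)$ depend only on $G$ and $d$. Let $D=\dim G$ and
$$\eta=\beta^{-b},\qquad K=\beta^{1/10},\qquad\eps=\beta^{-2/5}.$$
Let $\ell$ be the power of two with $\eta^{-(d+7)}\leq\ell<2\eta^{-(d+7)}$. We will use without further comment that
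\begin{equation}
N_t\leq\eta^{-1}\leq\ell,\qquad\ell^{2d+6}\leq\beta^{1/100},\qquad\frac{N_t\log\beta}{\ell}=o(\eta^{d+5}).
\end{equation}

A link or plaquette lies \textit{over} a subset of space if its spatial projection is contained in that subset. A \textit{block} is a translate of $B_0=\Z/N_t\times[0,\ell]^d$ by a vector in $\ell\Z^d$. There are $M^d$ blocks, where $M=L/\ell$ is even. The links of $B_0$ over $\partial[0,\ell]^d$ are its \textit{boundary links}, and the others are \textit{interior}. For a block $B$, put
$$S_B=\sum_{p\subset B}w_p\,s(U_p),$$
where $1/w_p$ is the number of blocks containing $p$. Thus $S=\sum_BS_B$ and $2^{-d}\leq w_p\leq1$. We have $w_p=1$ whenever $p$ contains an interior link.

Given values $u$ on the boundary links of $B$, define
\begin{equation}
\cZ_B(u)=\int e^{-\beta S_B}\,dU,\qquad E(u)=\min\beta S_B,
\end{equation}
where the integral and the minimum are over the interior links. Both are invariant under gauge transformations of $u$. We write $P_u$ for the Polyakov loop at the lowest corner of $B$. If $\Omega$ is a box made of blocks, we put $S_\Omega=\sum_{B\subset\Omega}S_B$ and define $\cZ_\Omega(u)$ in the same way. We write $|\Omega|$ for its spatial volume.

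\subsection{Reflection positivity}

Fix $j\geq1$ and an integer $a$, and let $\Theta$ be the reflection $x_j\mapsto2a-x_j$. Conditionally on the links in the two hyperplanes $x_j=a$ and $x_j=a+L/2$, the two halves of $\Lambda$ are independent and are exchanged in law by $\Theta$. So the measure is reflection positive. In particular, if an event $\cN$ depends only on one closed half, then
\begin{equation}\label{eq:RP}
\PP(\cN\cap\Theta\cN)\geq\PP(\cN)^2 .
\end{equation}

We use the chessboard estimate \cite{FILS}, \cite[Theorem 5.8]{Bis} in the following form. Tile $\Lambda$ by $n$ congruent closed boxes, each containing the whole time circle, so that in each spatial direction the number of boxes is even or equal to one. Let $F\geq0$ be a bounded function of the links in one box, invariant under the reflections of that box in the subdivided directions. Let $F_B$ be its translate to the box $B$. Then, for every set $\Gamma$ of boxes,
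\begin{equation}\label{eq:chess}
\Big<\prod_{B\in\Gamma}F_B\Big>\leq\zeta^{|\Gamma|},\qquad\zeta=\Big<\prod_{\text{all }B}F_B\Big>^{1/n}.
\end{equation}

We also need \eqref{eq:chess} in the presence of the twist $H_{z,L}$. By translation invariance, we may place the stack at $x_1=L-1$. Extend $U$ from $0\leq x_1<L$ to a configuration $\tilde U$ on $\Z/N_t\times\Z^d$ that is periodic in directions $2,\dots,d$ and satisfies $\tilde U(\cdot+Le_1)=C_z\tilde U$. Then
\begin{equation}\label{eq:twist}
H_{z,L}\,e^{-\beta S(U)}=\prod_Be^{-\beta S_B(\tilde U)},\qquad\tilde P(y+Le_1)=z\tilde P(y),
\end{equation}
where the product is over the blocks lying over $[0,L]^d$ and $\tilde P$ is the Polyakov loop of $\tilde U$.

\begin{Lemma}\label{Lem:twistchess}
Let the boxes be the blocks, and let $F$ and $\zeta$ be as in \eqref{eq:chess}. Then
$$\Big<H_{z,L}\prod_{B\in\Gamma}F_B(\tilde U)\Big>\leq\zeta^{|\Gamma|}.$$
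\end{Lemma}

\begin{proof}
Write $\Gamma=\Gamma_1\sqcup\Gamma_2$ according to the halves $0\leq x_1\leq L/2$ and $L/2\leq x_1\leq L$. Let $k_i(u,u')$ be the integral of $\prod_{B\in\Gamma_i}F_B\prod_Be^{-\beta S_B}$ over the $i$th half, with values $u,u'$ on its two faces; the second product is over the blocks of that half. By \eqref{eq:twist}, the expectation equals
$$\cZ^{-1}\iint k_1(u,u')\,k_2(u',C_zu)\,du\,du'\leq\prod_{i=1}^2\Big(\cZ^{-1}\iint k_i^2\Big)^{1/2},$$
because $C_z$ preserves $du$. Now $\cZ^{-1}\iint k_i^2$ is the untwisted expectation of the product of the $F_B$ over $\Gamma_i$ and its mirror image. By \eqref{eq:chess} it is at most $\zeta^{2|\Gamma_i|}$.
\end{proof}

\subsection{Gauge fixing}

For $\theta\in\ft$, let $\bar U^\theta$ be the flat configuration with $\bar U_0^\theta=e^{\theta/N_t}$ and $\bar U_j^\theta=1$ for $j\geq1$. The linearized curvature at $\bar U^\theta$ of a $\g$-valued function $A$ on links is
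$$(d_\theta A)_{(x;\mu,\nu)}=\nabla_\mu A_\nu(x)-\nabla_\nu A_\mu(x),\qquad\nabla_\mu A_\nu(x)=\Ad(\bar U_\mu^\theta)A_\nu(x+e_\mu)-A_\nu(x).$$
Indeed, if $U_e=\exp(\beta^{-1/2}A_e)\bar U^\theta_e$ with all $\|A_e\|\leq\beta^{1/2}\eps$, then $U_p=1+\beta^{-1/2}(d_\theta A)_p+O(\eps^2)$. Hence
\begin{equation}\label{eq:Taylor}
\beta s(U_p)=\tfrac12\|(d_\theta A)_p\|^2+O(\beta^{-1/5}).
\end{equation}

The next two lemmas use only the fact that $\|\cdot\|$ is invariant under left and right multiplication by $G$.

\begin{Lemma}\label{Lem:gauge}
Let $U$ be a configuration on $B_0$.
\begin{enumerate}
\item Given a spatial lattice path from $y$ to $y'$, there is $h\in G$ with $\|P(y)-hP(y')h^{-1}\|\leq\sum_p\|U_p-1\|$, the sum being over the time-like plaquettes over the path.
\item If $P(0)$ is conjugate to $e^\theta$, then after a gauge transformation
$$\max_e\|U_e-\bar U^\theta_e\|\leq d\ell\,\max_p\|U_p-1\|.$$
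\end{enumerate}
\end{Lemma}

\begin{proof}
For $p=(x;0,j)$ we have $\|U_0(x)U_j(x+e_0)-U_j(x)U_0(x+e_j)\|=\|U_p-1\|$. Telescoping around the time circle and then along the path gives (i).

For (ii), first make all the time-like links over $0$ equal to $e^{\theta/N_t}$. In each time slice, set equal to $1$ the links of the tree that joins $0$ to $y$ by moving in direction $1$, then in direction $2$, and so on. Each remaining spatial link is then a product of at most $d\ell$ conjugates of plaquette variables or their inverses. Time-like links over the two ends of a tree edge differ by one plaquette variable, and the tree has depth $d\ell$.
\end{proof}

With the boundary links fixed, we use the \textit{axial gauge}, in which $U_1(x)=1$ on all interior links $(x,1)$ with $0\leq x_1\leq\ell-2$. These links form a forest that joins each interior site to the boundary. So every configuration can be put in axial gauge without changing $u$, and imposing this gauge does not change $\cZ_{B_0}(u)$. We call the remaining interior links \textit{free}. Their number is $dN_t\ell^d+O(N_t\ell^{d-1})$.

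\begin{Lemma}\label{Lem:axial}
If $U$ is in axial gauge, then
$$\max_e\|U_e-\bar U_e^\theta\|\leq C\ell^2\Big(\max_p\|U_p-1\|+\max_{e\ \mathrm{boundary}}\|U_e-\bar U_e^\theta\|\Big).$$
If $A$ vanishes on the gauge-fixed links, the same inequality holds with $\|A_e\|$ in place of $\|U_e-\bar U_e^\theta\|$ and $\|(d_\theta A)_p\|$ in place of $\|U_p-1\|$.
\end{Lemma}

\begin{proof}
In both cases, the deviation on one side of a plaquette is at most the deviation of the plaquette plus the deviations on the other three sides. Let $X$ denote the quantity in parentheses. A free link in a direction $\mu\neq1$ is reached from the face $x_1=0$ by fewer than $\ell$ plaquettes of type $(1,\mu)$. Their sides in direction $1$ are gauge-fixed or are boundary links, so its deviation is at most $C\ell X$. The other free links are the $(x,1)$ with $x_1=\ell-1$. Each is reached from the face $x_2=0$ by fewer than $\ell$ plaquettes of type $(1,2)$, whose sides in direction $2$ have just been estimated.
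\end{proof}

\section{Perturbation Theory}\label{Sec:Pert}

\subsection{The one-loop potential}

\begin{Lemma}\label{Lem:v}
We have $|v'(\phi)|\leq CN_t^{-d}$ and $v(\phi)\geq cN_t^{-d}\sin^2(\phi/2)$. Consequently,
\begin{equation}\label{eq:size}
c\,\beta^{1/2}N_t^{-(d+1)/2}\leq\spert\leq C\beta^{1/2}N_t^{-(d+1)/2}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $c|\xi|\leq\omega(\xi)\leq|\xi|$. The $\phi$-derivative of the integrand in \eqref{eq:V} is bounded by $1/(2\sinh(N_t\omega/2))$. The integral of this bound is $O(N_t^{-d})$ since $d\geq2$. For the lower bound, keep only the region $|\xi|\leq1/N_t$. Since $v(0)=0$, the two bounds give \eqref{eq:size}.
\end{proof}

Give $G$ the bi-invariant Riemannian metric induced by $\|\cdot\|$. Since $G$ is simply connected, each $P\in G$ is conjugate to $e^{\theta(P)}$ for a unique $\theta(P)$ in the alcove $\{\theta\in\ft:0\leq\alpha(\theta)\leq2\pi\text{ for all }\alpha>0\}$, see \cite[Chapter V.7]{BtD}. In particular, $\theta(z)=2\pi Y_z$. We recall the proof of the following standard fact.

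\begin{Lemma}\label{Lem:alcove}
The map $P\mapsto\theta(P)$ is $1$-Lipschitz. Hence $V$ is Lipschitz with constant $CN_t^{-d}$.
\end{Lemma}

\begin{proof}
A shortest geodesic $t\mapsto Pe^{tX}$ between two conjugacy classes is orthogonal to the class of $P$, which means that $\Ad(P)X=X$. Therefore $P$ and $e^{\R X}$ lie in a common maximal torus. After conjugation, the geodesic is the image under $\exp$ of a segment in $\ft$ of the same length. Folding $\ft$ onto the alcove by affine Weyl reflections does not increase distances.
\end{proof}

\subsection{The wall of least action}

Identity \eqref{eq:kappa} writes the gradient energy as a sum over roots, just like the potential. It was used in \cite{GK} to evaluate $\mathcal I$ along straight paths. It also bounds $\mathcal I$ along all other paths.

\begin{Proposition}\label{Prop:straight}
Let $w\geq0$ be continuous on $[0,2\pi]$. For every Lipschitz path $P(t)$ from $1$ to $z$,
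\begin{equation}\label{eq:length}
\int\Big(\sum_{\alpha>0}w\big(\alpha(\theta(P))\big)\Big)^{1/2}\|P'\|\,dt\geq\frac{n(z)}{\sqrt\kappa}\int_0^{2\pi}\sqrt{w(\phi)}\,d\phi .
\end{equation}
If $w(0)=0$, equality holds for $P(t)=e^{tY_z}$, $0\leq t\leq2\pi$.
\end{Proposition}

\begin{proof}
Put $\phi_\alpha(t)=\alpha(\theta(P(t)))$. By Lemma \ref{Lem:alcove} and \eqref{eq:kappa}, we have $\kappa\|P'\|^2\geq\sum_{\alpha>0}(\phi_\alpha')^2$ almost everywhere. By Cauchy-Schwarz, the integrand is at least $\kappa^{-1/2}\sum_{\alpha>0}\sqrt{w(\phi_\alpha)}\,|\phi'_\alpha|$. Exactly $n(z)$ of the functions $\phi_\alpha$ end at $2\pi$, and all of them start at $0$. This proves \eqref{eq:length}. The case of equality follows from $\|Y_z\|^2=n(z)/\kappa$.
\end{proof}

For $\lambda>0$, define the profile $\phi_\lambda$ by
\begin{equation}\label{eq:profile}
\phi_\lambda(0)=0,\qquad\phi_\lambda'=\sqrt{2\kappa N_t\big(v(\phi_\lambda)+\lambda^2\big)/\beta}
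\end{equation}
until it reaches $2\pi$, and let it be constant afterwards. It reaches $2\pi$ by time $C\lambda^{-1}\sqrt{\beta/N_t}$. Up to that time, the integrand of $\mathcal I(e^{\phi_\lambda Y_z})$ is at most $2n(z)(v(\phi_\lambda)+\lambda^2)$, and afterwards it vanishes. Changing variables from $t$ to $\phi$ gives
\begin{equation}\label{eq:profileaction}
\mathcal I(e^{\phi_\lambda Y_z})\leq n(z)\sqrt{\frac{2\beta}{\kappa N_t}}\int_0^{2\pi}\sqrt{v(\phi)+\lambda^2}\,d\phi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm1}(i)]
The integrand of \eqref{eq:I} is at least $\sqrt{2\beta V(P)/N_t}\,\|P'\|$. So $\mathcal I\geq\spert$ by Proposition \ref{Prop:straight} with $w=v$. For the converse, let $\lambda\to0$ in \eqref{eq:profileaction}.
\end{proof}

\subsection{Laplace's method on one block}

In exponential coordinates, Haar measure has the form $c_G(1+O(\|X\|^2))dX$. Define the Gaussian free energy per spatial site by
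$$f=-dN_t\log\big(c_G(2\pi/\beta)^{D/2}\big)+f_0,\qquad f_0=\frac{(d-1)D}{2}\int_{[-\pi,\pi]^d}\log(2\cosh N_t\omega-2)\frac{d\xi}{(2\pi)^d}.$$
Its value will cancel, and we only need that $|f|\leq CN_t\log\beta$. In particular $\ell^d|f|=o(K)$.

\begin{Proposition}\label{Prop:Laplace}
For every boundary condition $u$ with $E(u)\leq K$,
\begin{equation}\label{eq:Laplace}
\Big|\log\cZ_B(u)+E(u)+\ell^d\big(f+V(P_u)\big)\Big|\leq\eta^{d+5}\ell^d .
\end{equation}
\end{Proposition}

\begin{proof}
Take $B=B_0$ and $\theta=\theta(P_u)$. Any configuration with $\beta S_B\leq2K$ has $\|U_p-1\|\leq C\beta^{-9/20}$ for all $p$. Applying Lemma \ref{Lem:gauge}(ii) to a minimizer of $S_B$, we may assume that $u$ is within $C\ell\beta^{-9/20}$ of $\bar U^\theta$ on every boundary link. Now pass to axial gauge and write $U_e=\exp(\beta^{-1/2}A_e)\bar U_e^\theta$. On boundary links $A$ is fixed, with $\|A_e\|\leq C\ell\beta^{1/20}$.

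Let $\mathcal R$ be the region in which $\|A_e\|\leq\beta^{1/2}\eps=\beta^{1/10}$ on all free links. By Lemma \ref{Lem:axial}, every configuration with $\beta S_B\leq2K$ lies in $\mathcal R$. So the complement of $\mathcal R$ contributes at most $e^{-2K}$ to $\cZ_B(u)$. On $\mathcal R$, equation \eqref{eq:Taylor} gives
\begin{equation}\label{eq:quad}
|\beta S_B-q(A)|\leq1,\qquad q(A)=\tfrac12\sum_pw_p\|(d_\theta A)_p\|^2 .
\end{equation}
Also, on $\mathcal R$ the Haar measure of the free links is $(c_G\beta^{-D/2})^{n}(1+o(1))\,dA$, where $n$ is their number.

Let $A^0$ minimize $q$ over all values of the free variables. Then $q(A^0+A')=q(A^0)+\frac12\ev{A',\cQ A'}$, where $\ev{A',\cQ A'}=\sum_p\|(d_\theta A')_p\|^2$ for $A'$ supported on free links. By the linear part of Lemma \ref{Lem:axial},
\begin{equation}\label{eq:Qbound}
c\,\ell^{-d-5}\leq\cQ\leq C .
\end{equation}
A minimizer of $S_B$ lies in $\mathcal R$, so $q(A^0)\leq E(u)+1$ by \eqref{eq:quad}. The linear part of Lemma \ref{Lem:axial} now gives $\max_e\|A_e^0\|\leq C\ell^3\beta^{1/20}\leq\frac12\beta^{1/10}$. Thus $A^0\in\mathcal R$, and \eqref{eq:quad} yields $|q(A^0)-E(u)|\leq1$.

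The normalized Gaussian measure proportional to $e^{-q}dA$ has mean $A^0$. By \eqref{eq:Qbound}, the trace of its covariance is at most $C\ell^{2d+6}$. Chebyshev's inequality shows that it gives mass at least $\frac12$ to $\mathcal R$. Therefore the logarithm of the contribution of $\mathcal R$ to $\cZ_B(u)$ is
$$n\log\big(c_G(2\pi/\beta)^{D/2}\big)-\tfrac12\log\det\cQ-E(u)+O(1).$$
By Lemma \ref{Lem:det}, this equals $-E(u)-\ell^d(f+V(P_u))+O(N_t\ell^{d-1}\log\beta)$. It exceeds $-3K/2$, so the term $e^{-2K}$ is negligible, and \eqref{eq:Laplace} follows.
\end{proof}

\begin{Corollary}\label{Cor:box}
Let $\Omega$ be a box made of blocks.
\begin{enumerate}
\item For every $u$, we have $\log\cZ_\Omega(u)\leq-|\Omega|(f-\eta^{d+5})$.
\item Let $U^*$ be a configuration on $\Omega$ with boundary values $u^*$, such that $\beta S_B(U^*)\leq K/2$ for all $B\subset\Omega$. Let $P_B^*$ be its Polyakov loop at the lowest corner of $B$. Then
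$$\log\cZ_\Omega(u^*)\geq-\beta S_\Omega(U^*)-\ell^d\sum_{B\subset\Omega}V(P_B^*)-|\Omega|(f+2\eta^{d+5}).$$
\item The full partition function satisfies $\log\cZ\geq-L^d(f+2\eta^{d+5})$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Fix all the links that lie on the boundary of some block. The remaining integral is then a product of factors $\cZ_B$. Statement (i) holds for each factor: use \eqref{eq:Laplace} if $E\leq K$, and $\cZ_B\leq e^{-E}$ otherwise.

For (ii), restrict each of these links that is integrated over to lie within $1/\beta$ of its value in $U^*$. This costs a factor $\beta^{-CN_t\ell^{d-1}}$ per block. On the restricted set, the boundary values $u$ of a block $B$ satisfy $E(u)\leq\beta S_B(U^*)+CN_t\ell^{d-1}\leq K$ and $V(P_u)\leq V(P_B^*)+C/\beta$. Now apply \eqref{eq:Laplace}. The same argument on $\Lambda$ with $U^*=1$ gives (iii).
\end{proof}

\section{Exact Tension vs. the One-Loop Formula}\label{Sec:Exact}

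In this section we fix
$$\lambda=\eta N_t^{-d/2}.$$
By Lemma \ref{Lem:v}, changing $\sqrt v$ by at most $\lambda$ in \eqref{eq:pert} changes $\spert$ by a factor $1+O(\eta)$. Put $v_-=(\max\{\sqrt v-\lambda,0\})^2$, and let $V_-$ be obtained from $V$ by replacing $v$ with $v_-$. The function $V_-$ is also Lipschitz with constant $CN_t^{-d}$.

The distance from $e^\theta$ to $Z(G)$ is comparable to $\max_\alpha\mathrm{dist}(\alpha(\theta),2\pi\Z)$, and $v-v_-\geq\min\{v,\lambda^2\}$. By Lemma \ref{Lem:v}, we can therefore choose $\delta=c_1\eta^2$ and then $\Delta=c_2\eta^{d+4}$, with small constants $c_1,c_2>0$, so that
\begin{align}
V_-(P)&=0&&\text{if }\|P-z'\|\leq2\delta\text{ for some }z'\in Z(G),\label{eq:flat}\\
V(P)-V_-(P)&\geq\Delta&&\text{if }\|P-z'\|\geq\delta/2\text{ for all }z'\in Z(G).\label{eq:gap}
\end{align}

\begin{Definition}
A block is \textit{good with label} $z'\in Z(G)$ if $\|P(y)-z'\|\leq\delta$ for every spatial site $y$ on its boundary. A block is \textit{bad} if it is not good with any label.
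\end{Definition}

Two good blocks that share a site have the same label.

\subsection{Lower bound on the tension}\label{Sec:Lower}

For $P_1,P_2\in G$, let $\rho(P_1,P_2)$ be the infimum of
$$\int\sqrt{2V_-(P)/N_t}\;\|P'\|\,dt$$
over Lipschitz paths from $P_1$ to a conjugate of $P_2$. This is a pseudometric on conjugacy classes, and it is invariant under multiplication by $Z(G)$. By \eqref{eq:flat}, we have $\rho(P,z')=0$ if $z'$ is central and $\|P-z'\|\leq\delta$. Proposition \ref{Prop:straight} with $w=v_-$ gives
\begin{equation}\label{eq:rho}
\sqrt\beta\,\rho(1,z)\geq(1-C\eta)\,\spert .
\end{equation}

\Step{i}{A weight for bad blocks.}

Define functions of the boundary values of $B_0$ by
$$J=\sqrt\beta\sum_{y\in\{1,\dots,\ell-1\}^{d-1}}\rho\big(P(0,y),P(\ell,y)\big),\qquad F=\mathbf 1_{\mathrm{bad}}\,\exp\big(J+\tfrac12\Delta\ell^d\big).$$
Both are invariant under the reflections of the block and under the center.

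\begin{Lemma}\label{Lem:zeta}
For this $F$, the constant $\zeta$ in \eqref{eq:chess} is at most $e^{-1/\eta}$.
\end{Lemma}

\begin{proof}
Integrating out the interiors of all blocks and using Corollary \ref{Cor:box}(iii), we get
\begin{equation}\label{eq:zetasup}
\zeta\leq e^{\ell^d(f+2\eta^{d+5})}\sup_uF(u)\cZ_{B_0}(u).
\end{equation}
Fix a bad $u$, and let $D_y=\min_{h\in G}\|P(0,y)-hP(\ell,y)h^{-1}\|$. Apply Lemma \ref{Lem:gauge}(i) to a minimizer of $S_{B_0}$ and the straight path from $(0,y)$ to $(\ell,y)$. For the $y$ occurring in $J$, these paths involve disjoint sets of $N_t\ell$ plaquettes, all of weight one. So Cauchy-Schwarz gives
$$\sum_y\frac{\beta D_y^2}{2N_t\ell}\leq E(u).$$
Suppose that a number $V_*$ satisfies $\rho(P(0,y),P(\ell,y))^2\leq2V_*D_y^2/N_t$ for all $y$. The inequality of arithmetic and geometric means then gives
\begin{equation}\label{eq:Young}
J(u)\leq tE(u)+t^{-1}\ell^dV_*\qquad\text{for every }t>0.
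\end{equation}

First let $E(u)>K$. We may always take $V_*=C$. With $t=\frac12$ and $\cZ_{B_0}(u)\leq e^{-E(u)}$, we find $F\cZ_{B_0}\leq\exp(-K/2+C\ell^d)\leq\exp(-\ell^d(f+1))$.

Now let $E(u)\leq K$. By Lemma \ref{Lem:gauge}(i), every Polyakov loop on the boundary is conjugate to an element within $CN_t\ell\beta^{-9/20}\leq\eps$ of $P_u$. Since $u$ is bad and $\eps\leq\delta/2$, inequality \eqref{eq:gap} applies to $P_u$. Furthermore, the classes of $P(0,y)$ and $P(\ell,y)$ are joined by a geodesic of length at most $(1+C\eps)D_y$, along which $V_-\leq V_-(P_u)+C\eps$. So we may take $V_*=V_-(P_u)+C\eps$. Combining \eqref{eq:Young} at $t=1$ with \eqref{eq:Laplace}, the terms $E(u)$ cancel, and
$$\log(F\cZ_{B_0})\leq-\ell^d\big(f+V(P_u)-V_-(P_u)-\tfrac12\Delta-2\eta^{d+5}\big)\leq-\ell^d\big(f+\tfrac12\Delta-2\eta^{d+5}\big).$$

Inserting the two cases in \eqref{eq:zetasup} gives $\zeta\leq e^{-\Delta\ell^d/4}\leq e^{-1/\eta}$.
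\end{proof}

\Step{ii}{The twisted partition function.}

Consider the configuration $\tilde U$ of \eqref{eq:twist}, and index its blocks by $\Z^d$. The set of bad blocks is $M\Z^d$-periodic, and translation by $Me_1$ multiplies the labels of good blocks by $z$. A \textit{cluster} is a nearest neighbor connected component of the set of bad blocks. Call it \textit{large} if its $\ell^\infty$-diameter is at least $M/2$. Let $\tilde\Gamma$ be the union of the large clusters, and let $\Gamma(U)$ be its image in $(\Z/M)^d$. Every component of $\Gamma(U)$ has at least $M/2$ elements. We claim that
\begin{equation}\label{eq:claim}
\sum_{B\in\Gamma(U)}\big(J_B+\tfrac12\Delta\ell^d\big)\geq M^{d-1}(\ell-1)^{d-1}\sqrt\beta\,\rho(1,z).
\end{equation}

It suffices to show that each of the $M^{d-1}$ columns of blocks in direction $1$ contributes at least $(\ell-1)^{d-1}\sqrt\beta\rho(1,z)$. A column contained in $\Gamma(U)$ contributes at least $\frac12L\Delta\ell^{d-1}$. This is enough, since $L\geq\beta^2$ and $\rho\leq C$.

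For the other columns we use Lemma \ref{Lem:cluster}. It provides a modified label on the complement of $\tilde\Gamma$ that takes the same value on nearest neighbors and is multiplied by $z$ under translation by $Me_1$. It also says that blocks adjacent to $\tilde\Gamma$ are good and keep their original labels. Since $z\neq1$, no column can avoid $\tilde\Gamma$. So one period of the column meets $\tilde\Gamma$ in maximal runs $I_1,\dots,I_m$ with $m\geq1$. Let $z_i$ be the label of the block just before $I_i$. The block just after $I_i$ then has label $z_{i+1}$, where $z_{m+1}=zz_1$.

Follow a lattice line in direction $1$ through the interior of the column. It enters $I_i$ at a site where $\rho(\tilde P,z_i)=0$, and it leaves $I_i$ at a site where $\rho(\tilde P,z_{i+1})=0$. By the triangle inequality, its contribution to the sum of the $J_B$ is at least
$$\sqrt\beta\sum_{i=1}^m\rho(z_i,z_{i+1})\geq\sqrt\beta\,\rho(z_1,zz_1)=\sqrt\beta\,\rho(1,z).$$
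There are $(\ell-1)^{d-1}$ such lines, and \eqref{eq:claim} follows.

The left side of \eqref{eq:claim} is the logarithm of $\prod_{B\in\Gamma(U)}F_B(\tilde U)$. Sum over the possible values $\Gamma$ of $\Gamma(U)$ and apply Lemma \ref{Lem:twistchess}. This gives
$$\ev{H_{z,L}}\exp\big(M^{d-1}(\ell-1)^{d-1}\sqrt\beta\,\rho(1,z)\big)\leq\sum_\Gamma\zeta^{|\Gamma|}\leq\exp\Big(M^d\sum_{j\geq M/2}(C\zeta)^j\Big)\leq2 .$$
Here we used that there are at most $M^dC^j$ connected sets of $j$ blocks, together with Lemma \ref{Lem:zeta}. By \eqref{eq:rho},
\begin{equation}\label{eq:lowerL}
\sigma_z(L,L)\geq(1-C\eta)\,\spert .
\end{equation}

\Step{iii}{Loops of any size.}

Tile $\Lambda$ by the products of $\Z/N_t\times\Z/L$ with unit cubes in directions $2,\dots,d$. Each tile contains $2^{d-1}$ plaquettes of $\mathcal P_L$. Assign to it the function
$$\exp\Big(-\beta\,2^{1-d}\sum_p\big(s(z^{-1}U_p)-s(U_p)\big)\Big),$$
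the sum being over those plaquettes. The product over all tiles is $H_{z,L}$. The product over the $R^{d-1}$ tiles with lowest corner in $[0,R)^{d-1}$ is $H_{z,R}\,e^{O(\beta R^{d-2})}$. So \eqref{eq:chess} gives $\sigma_z(R,L)\geq\sigma_z(L,L)-C\beta/R$. By \eqref{eq:size} we have
\begin{equation}\label{eq:room}
\eta\,\spert\geq c\beta^{49/100},
\end{equation}
and $\beta/R\leq1$. We conclude from \eqref{eq:lowerL} that
\begin{equation}\label{eq:lower}
\sigma_z(R,L)\geq(1-C\eta)\,\spert .
\end{equation}

\subsection{Upper bound on the tension}\label{Sec:Upper}

Let $\phi=\phi_\lambda$ be the profile \eqref{eq:profile}, and let $W$ be the least multiple of $\ell$ with $\phi(W)=2\pi$. Then $W$ is even, and
\begin{equation}\label{eq:W}
0\leq\phi'\leq C\beta^{-1/2},\qquad W\leq C\eta^{-1}\beta^{1/2}N_t^{(d-1)/2}\leq\beta^{3/5}.
\end{equation}

\Step{i}{Flattening the field on two planes.}

Put $r=\beta^{-47/100}$. For a subset $X$ of space, let $\cN_\theta(X)$ be the event that $\|U_e-\bar U_e^\theta\|\leq r$ for all links over $X$.

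\begin{Lemma}\label{Lem:flatten}
There is $\theta_0\in\ft$ with $\|\theta_0\|\leq2\delta$ such that $\cN=\cN_{\theta_0}(\{0,W\}\times[0,R-1]^{d-1})$ satisfies
$$\PP(\cN)\geq\exp(-CN_tR^{d-1}\log\beta).$$
\end{Lemma}

\begin{proof}
By Jensen's inequality, $\ev{\beta S}\leq\log\ev{e^{\beta S}}=-\log\cZ$. Corollary \ref{Cor:box}(iii) and translation invariance give $\ev{\beta S_{B_0}}\leq\ell^d(f+1)=o(\beta^{1/50})$. Since $F\geq\mathbf 1_{\mathrm{bad}}$, the block $B_0$ is bad with probability at most $\zeta$. All labels are equally likely, by center symmetry. So with probability at least $1/(2|Z(G)|)$, the block $B_0$ is good with label $1$ and has $\beta S_{B_0}\leq\beta^{1/50}$.

On this event, $P(0)$ is conjugate to some $e^\theta$ with $\|\theta\|\leq2\delta$. By Lemma \ref{Lem:gauge}(ii), a gauge transformation $\gamma$ brings $U$ within $C\ell\beta^{-49/100}\leq r/3$ of $\bar U^\theta$ on $B_0$. Let $X_0=\{0\}\times[0,1]^{d-1}$. Fix an $r/3$-net of the ball $\|\theta\|\leq2\delta$ with at most $\beta^C$ points. Any gauge transformation that is within $r/6$ of $\gamma$ at the $2^{d-1}N_t$ sites over $X_0$ maps $U$ into $\cN_{\theta'}(X_0)$ for some $\theta'$ in the net. Such transformations have Haar measure at least $\beta^{-CN_t}$. Since $\PP$ is gauge invariant, averaging over gauge transformations gives $\sum_{\theta'}\PP(\cN_{\theta'}(X_0))\geq\beta^{-CN_t}$. Hence some $\theta_0$ in the net has $\PP(\cN_{\theta_0}(X_0))\geq\beta^{-CN_t}$.

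Spatial reflections preserve $\bar U^{\theta_0}$, so $\Theta\cN_{\theta_0}(X)=\cN_{\theta_0}(\Theta X)$. Let $R_1\leq\min\{2R,L\}$ be the least power of two with $R_1\geq R$. Use \eqref{eq:RP} repeatedly to double $X_0$ in directions $2,\dots,d$. The result is
$$\PP\big(\cN_{\theta_0}(\{0\}\times[0,R_1]^{d-1})\big)\geq\beta^{-CN_tR_1^{d-1}}.$$
One more use of \eqref{eq:RP}, for the hyperplane $x_1=W/2$, finishes the proof.
\end{proof}

\Step{ii}{Reduction to a slab.}

Let $R'$ be the largest multiple of $\ell$ that is less than $R$, and put
$$\Omega=\Z/N_t\times[0,W]\times[0,R']^{d-1}.$$
Translate the stack $\mathcal P_R$ to $x_1=W-1$. Given a configuration $U$ on $\Omega$ with boundary values $u$, let $U'$ and $u'$ be obtained by applying $C_z$ on the face $x_1=W$ only. This replaces $U_p$ by $z^{-1}U_p$ for the plaquettes of the stack that lie in $\Omega$, and it changes no other plaquette of $\Omega$. All but $O(\ell R^{d-2})$ plaquettes of the stack occur in $S_\Omega$ with weight one. Hence
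$$H_{z,R}\geq e^{-C\beta\ell R^{d-2}}\,e^{-\beta(S_\Omega(U')-S_\Omega(U))}.$$
The event $\cN$ does not involve the interior links of $\Omega$. Conditioning on all the other links, we obtain
\begin{equation}\label{eq:slab}
\ev{H_{z,R}}\geq e^{-C\beta\ell R^{d-2}}\;\PP(\cN)\;\inf_u\frac{\cZ_\Omega(u')}{\cZ_\Omega(u)} .
\end{equation}
The infimum is over the $u$ that are within $r$ of $\bar U^{\theta_0}$ on the two \textit{end faces} $x_1=0$ and $x_1=W$.

\Step{iii}{Inserting the wall.}

Fix such a $u$. Apply to $u'$ the gauge transformation that equals $e^{-2\pi tY_z/N_t}$ at the sites of the face $x_1=W$ with $x_0\equiv t$, $1\leq t\leq N_t$, and equals $1$ elsewhere. On that face it carries $C_z\bar U^{\theta_0}$ to $\bar U^{\theta_0+2\pi Y_z}$. So we may assume that $u'$ is within $r$ of $\bar U^{\theta_0}$ on the face $x_1=0$, and within $r$ of $\bar U^{\theta_0+2\pi Y_z}$ on the face $x_1=W$.

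Let $U^*$ agree with $u'$ on the end faces, and on all other links let
$$U_0^*(x)=\exp\Big(\frac{\theta_0+\phi(x_1)Y_z}{N_t}\Big),\qquad U_j^*(x)=1\quad(j\geq1).$$
Its boundary values $u^*$ differ from $u'$ on $O(N_tWR^{d-2})$ links. Therefore
\begin{equation}\label{eq:lateral}
\log\cZ_\Omega(u')\geq\log\cZ_\Omega(u^*)-C\beta N_tWR^{d-2}.
\end{equation}

A plaquette that has a link in an end face satisfies $\beta s(U_p^*)\leq C\beta r^2=C\beta^{3/50}$. Among the remaining plaquettes, only those of type $(0,1)$ are nontrivial. For these,
$$s(U_p^*)\leq\frac{\|Y_z\|^2}{2N_t^2}\big(\phi(x_1+1)-\phi(x_1)\big)^2\leq\frac{\|Y_z\|^2}{2N_t^2}\int_{x_1}^{x_1+1}(\phi')^2\,dt .$$
Thus $\beta S_B(U^*)\leq C\beta^{7/100}\leq K/2$ for every block, and
$$\beta S_\Omega(U^*)\leq(R')^{d-1}\Big(\frac{\beta\|Y_z\|^2}{2N_t}\int_0^W(\phi')^2\,dt+C\beta^{7/100}\Big).$$
Next, let $t$ be any value of the first coordinate in a block $B$. Lemma \ref{Lem:alcove} and \eqref{eq:W} give
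$$V(P_B^*)\leq V(e^{\phi(t)Y_z})+CN_t^{-d}\big(\delta+\ell\beta^{-1/2}+N_tr\big)\leq V(e^{\phi(t)Y_z})+CN_t^{-d}\eta^2 .$$

We now apply Corollary \ref{Cor:box}(ii) to $\cZ_\Omega(u^*)$ and Corollary \ref{Cor:box}(i) to $\cZ_\Omega(u)$. The terms $|\Omega|f$ cancel. Since $\eta^{d+5}\leq N_t^{-d}\eta^2$, we are left with
$$\log\frac{\cZ_\Omega(u)}{\cZ_\Omega(u^*)}\leq R^{d-1}\Big(\mathcal I(e^{\phi Y_z})+CWN_t^{-d}\eta^2+C\beta^{7/100}\Big).$$
By \eqref{eq:profileaction}, the first term in parentheses is at most $(1+C\eta)\spert$. By \eqref{eq:W} and \eqref{eq:size}, the second is at most $C\eta\,\spert$. Combining this with \eqref{eq:slab}, \eqref{eq:lateral} and Lemma \ref{Lem:flatten}, we get
$$\sigma_z(R,L)\leq(1+C\eta)\,\spert+C\Big(\beta^{7/100}+N_t\log\beta+\frac{\beta N_tW}{R}\Big).$$
Since $R\geq\beta^2$, the last three terms are $O(\eta\,\spert)$ by \eqref{eq:room}. Hence
\begin{equation}\label{eq:upper}
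\sigma_z(R,L)\leq(1+C\eta)\,\spert .
\end{equation}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Thm1}(ii) and (iii)]
Statement (ii) is the combination of \eqref{eq:lower} and \eqref{eq:upper}. For fixed $R$, the observable $H_{z,R}$ is a continuous function of finitely many links. So the bounds pass to weak limits as $L\to\infty$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
For $SU(N)$, the identity $\sum_{i<j}(\theta_i-\theta_j)^2=N\sum_i\theta_i^2$ for traceless $\theta$ shows that $\kappa=N$. For $z=e^{2\pi ik/N}$, the matrix $Y_z$ has two eigenvalues, with multiplicities $k$ and $N-k$. So $n(z)=k(N-k)$, and (i) follows from Theorem \ref{Thm1}.

For (ii), rescale $\xi$ by $1/N_t$ in \eqref{eq:V}. Since $\omega(\xi)\geq c|\xi|$ and $N_t\omega(\xi/N_t)\to|\xi|$, dominated convergence shows that for $0\leq\phi\leq2\pi$,
\begin{align*}
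\lim_{N_t\to\infty}N_t^3v(\phi)&=2\int_{\R^3}\log\frac{|1-e^{-|\xi|+i\phi}|^2}{(1-e^{-|\xi|})^2}\,\frac{d\xi}{(2\pi)^3}\\
&=\frac4{\pi^2}\sum_{j\geq1}\frac{1-\cos j\phi}{j^4}=\frac{\phi^2(2\pi-\phi)^2}{12\pi^2}.
\end{align*}
The functions $N_t^3v$ are uniformly bounded, so $N_t^{3/2}\int_0^{2\pi}\sqrt v\,d\phi\to2\pi^2/(3\sqrt3)$. Substituting this and $\beta=2/g^2$ in \eqref{eq:pert} gives \eqref{eq:cont}.
\end{proof}

\section{Discussion and Further Directions}

Our argument leaves several questions open.

\medskip
\noindent\textit{1. Can $N_t$ be exponentially large in $\beta$?} This is the regime of a continuum limit at fixed high temperature. One expects \eqref{eq:cont} to hold there with $g$ replaced by the running coupling. Proposition \ref{Prop:Laplace} would have to be replaced by a multiscale estimate, since a block containing the time circle would no longer be a small field region.

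\medskip
\noindent\textit{2. Is the two-loop correction also exact?} For $d=3$, the calculation in \cite{BGKP92} predicts a relative correction of order $g^2$, which is much smaller than our error term. Flattening two planes already costs a relative error of order $\beta^{-1/2}\log\beta$ for fixed $N_t$. A proof would therefore need a different way of separating the wall from the bulk.

\medskip
\noindent\textit{3. What does the wall look like?} We have estimated only its free energy, and we have not shown that $\sigma_z(R,L)$ converges at fixed $\beta$. It is natural to expect that the Polyakov loop follows the straight profile near a typical point of the wall, while the position of the wall fluctuates on larger scales.

\appendix

\section{The Determinant in Axial Gauge}

Let $\cQ$ be the operator on $\g$-valued functions of the free links that appears in the proof of Proposition \ref{Prop:Laplace}.

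\begin{Lemma}\label{Lem:det}
Uniformly in $\theta$,
$$\tfrac12\log\det\cQ=\ell^d\big(f_0+V(e^\theta)\big)+O(N_t\ell^{d-1}\log\ell).$$
\end{Lemma}

\begin{proof}
Put $m=\ell^{-d-3}$. By \eqref{eq:Qbound}, we have $\log\det(\cQ+m^2)=\log\det\cQ+O(1)$. Let $\cQ_{\mathrm{per}}$ be the operator of the form $\sum_p\|(d_\theta A)_p\|^2$ on the periodic lattice $\Z/N_t\times(\Z/\ell)^d$, restricted to fields with $A_1=0$.

The operators $\cQ+m^2$ and $\cQ_{\mathrm{per}}+m^2$ have the same compression to the fields supported on links in directions $\mu\neq1$ over $[2,\ell-2]^d$. This subspace has codimension $O(N_t\ell^{d-1})$ in both cases. Both operators have spectrum in $[m^2,C]$, and hence so do their Schur complements with respect to this subspace. It follows that
$$\log\det\cQ=\log\det(\cQ_{\mathrm{per}}+m^2)+O(N_t\ell^{d-1}\log\ell).$$

Complexify $\g$ and diagonalize $\Ad(e^{\theta/N_t})$. Its $D$ eigenvalues are $e^{i\gamma/N_t}$, where $\gamma$ runs over the numbers $\pm\alpha(\theta)$, $\alpha>0$, together with $\dim\ft$ zeros. On a Fourier mode, $\nabla_\mu$ acts by $\hat\xi_\mu=e^{i\xi_\mu}-1$, where $\xi_0\in(2\pi\Z+\gamma)/N_t$ and $\xi_j\in2\pi\Z/\ell$. The quadratic form becomes
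$$\sum_{\mu<\nu}|\hat\xi_\mu A_\nu-\hat\xi_\nu A_\mu|^2=|\hat\xi|^2|A|^2-|\langle\hat\xi,A\rangle|^2 .$$
On the subspace $A_1=0$, it has the eigenvalue $|\hat\xi|^2$ with multiplicity $d-1$, and one further eigenvalue $|\hat\xi_1|^2$. Thus
\begin{equation}\label{eq:modes}
\log\det(\cQ_{\mathrm{per}}+m^2)=\sum_\gamma\sum_{\xi_0,\dots,\xi_d}\Big((d-1)\log(|\hat\xi|^2+m^2)+\log(|\hat\xi_1|^2+m^2)\Big).
\end{equation}

For $t\geq0$, put $\omega_t=2\sinh^{-1}(\sqrt t/2)$. Factoring $X^n-e^{i\gamma}$ gives the identity
\begin{equation}\label{eq:product}
\prod_{j=0}^{n-1}\big(t+|e^{i(2\pi j+\gamma)/n}-1|^2\big)=2\cosh n\omega_t-2\cos\gamma .
\end{equation}
Take $\gamma=0$ and $n=\ell$. The average of $\log(t+|\hat\xi_j|^2)$ over $\xi_j\in2\pi\Z/\ell$ is then $\omega_t+\frac2\ell\log(1-e^{-\ell\omega_t})$. Letting $n\to\infty$ shows that its average over the whole circle is $\omega_t$. For $t\geq m^2$, the two averages differ by $O(\ell^{-1}\log\ell)$.

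We may therefore replace the spatial sums in \eqref{eq:modes} by integrals, one variable at a time, with total error $O(N_t\ell^{d-1}\log\ell)$. Since $0\leq\omega_{t+m^2}-\omega_t\leq m$, we may then set $m=0$ with an error $O(1)$. The term $\log|\hat\xi_1|^2$ integrates to $\omega_0=0$. Finally, we sum the other term over $\xi_0$ using \eqref{eq:product} with $n=N_t$. Up to the stated error, this gives
$$\log\det\cQ=(d-1)\,\ell^d\sum_\gamma\int_{[-\pi,\pi]^d}\log\big(2\cosh N_t\omega(\xi)-2\cos\gamma\big)\frac{d\xi}{(2\pi)^d}=2\ell^d\big(f_0+V(e^\theta)\big).\qedhere$$
\end{proof}

\section{Removing Small Clusters}

Two points of $\Z^d$ are \textit{adjacent} if they are nearest neighbors, and \textit{$*$-adjacent} if their $\ell^\infty$-distance is one. Blocks with $*$-adjacent indices share a site. For a finite connected set $X\subset\Z^d$, $d\geq2$, let the \textit{hull} $\bar X$ be the union of $X$ and the finite components of its complement. It is connected, it has the same diameter as $X$, and its complement is connected. Let $\partial X$ be the set of points outside $\bar X$ that are adjacent to $\bar X$; each such point is adjacent to $X$ itself. We use the known fact that $\partial X$ is $*$-connected, see \cite[Lemma 2.1]{DP} or \cite{Tim}.

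\begin{Lemma}\label{Lem:cluster}
In the setting of Section \ref{Sec:Lower}, there is a function $\chi:\Z^d\setminus\tilde\Gamma\to Z(G)$ with the following properties.
\begin{enumerate}
\item It takes equal values at adjacent points.
\item Every block outside $\tilde\Gamma$ and adjacent to it is good, with label given by $\chi$.
\item $\chi(\cdot+Me_1)=z\chi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call a cluster \textit{small} if it is not large. Distinct clusters are disjoint and not adjacent. If $X$ is small, then a large cluster cannot fit in $\bar X$. So $\bar X$ is disjoint from $\tilde\Gamma$ and not adjacent to it.

Let $X$ and $X'$ be distinct small clusters. Each lies in a single component of the complement of the other. If $X'$ lies in a finite one, then $\bar X'\subset\bar X$, and likewise with the roles reversed. Otherwise, $\bar X$ is a connected set that misses $X'$ and meets the infinite component of its complement, so $\bar X\cap\bar X'=\emptyset$. In this last case the hulls are not adjacent either, since adjacent points of the two hulls would have to lie in $X$ and $X'$.

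The hulls of small clusters have bounded size. So each is contained in a maximal one, and the maximal hulls are pairwise disjoint and not adjacent. For a maximal hull $\bar X$, the set $\partial X$ consists of good blocks and is $*$-connected. Hence all its blocks have the same label, and we let $\chi$ take this value on $\bar X$. The blocks that lie neither in $\tilde\Gamma$ nor in a maximal hull are good, and we let $\chi$ be their label.

Property (i) holds because $\partial X$ meets no maximal hull. Property (ii) holds because no hull is adjacent to $\tilde\Gamma$. Property (iii) holds because translation by $Me_1$ permutes the maximal hulls and multiplies labels by $z$.
\end{proof}

\end{document}
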